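\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\To}{\mathrm{T}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Dc}{\mathrm{D}^{\mathrm{coh}}}
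\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Higgs}{\mathrm{Higgs}}
\newcommand{\Flat}{\mathrm{Flat}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Hod}{\mathrm{Hod}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Hom}{\mathrm{Hom}}

\title[Twisted D-modules and DT theory]{Twisted D-modules on $\Bun_G$ and the DT theory of $\Sigma\times S^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a semisimple group and $C$ a smooth projective curve with underlying surface $\Sigma$. We prove that the Hochschild homology of coherent twisted D-modules on $\Bun_G(C)$ at irrational level is the Donaldson--Thomas cohomology of the character stack of $\Sigma\times S^1$. It is also the Donaldson--Thomas cohomology of the loop stack of semistable $G$-Higgs bundles. This gives loop nonabelian Hodge theory for every semisimple group. It also shows that the quantum geometric Langlands equivalence implies both topological mirror symmetry and Langlands duality for $\Sigma\times S^1$ on Donaldson--Thomas cohomology.
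\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
An oriented $(-1)$-shifted symplectic stack carries a perverse sheaf $\varphi$, the DT sheaf \cite{BBDJS,BBBBJ}. For the character stack of a closed $3$-manifold, its cohomology is the proposed state space of Kapustin--Witten theory at a generic parameter \cite{KW,SW}. To a Riemann surface the same theory should attach twisted D-modules on $\Bun_G$, the category that appears in quantum geometric Langlands. In a topological field theory, the value on $\Sigma\times S^1$ is the Hochschild homology of the value on $\Sigma$. In this paper we prove the resulting prediction.

\subsection{Loop stacks and the Langlands square}
Fix a connected semisimple complex group $G$ and a smooth connected projective curve $C$ of any genus $g$, with underlying surface $\Sigma$. The stacks $\Higgs^{\sst}_G$ of semistable Higgs bundles, $\Flat_G$ of flat connections and $\Loc_G(\Sigma)$ of local systems are $0$-shifted symplectic. Their loop stacks $\cL(-)=\mathrm{Map}(S^1,-)$ therefore carry DT sheaves, and $\cL\Loc_G(\Sigma)=\Loc_G(\Sigma\times S^1)$. Following \cite[Section 10.3]{BDIKP}, Kaubrys \cite{Kau25} records an expected square of isomorphisms
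\begin{equation}\label{square}
\begin{tikzcd}
\rH^*(\cL\Higgs^{\sst}_G,\varphi)\arrow[r,leftrightarrow]\arrow[d,leftrightarrow]&\rH^*(\Loc_G(\Sigma\times S^1),\varphi)\arrow[d,leftrightarrow]\\
\rH^*(\cL\Higgs^{\sst}_{G^\vee},\varphi)\arrow[r,leftrightarrow]&\rH^*(\Loc_{G^\vee}(\Sigma\times S^1),\varphi).
\end{tikzcd}
\end{equation}
The rows are loop nonabelian Hodge theory, whose $\mathrm{GL}_n$ version is proved in \cite{Kau25}. The left column is topological mirror symmetry, and the right column is Langlands duality for the $3$-manifold $\Sigma\times S^1$. We answer two questions.
\begin{enumerate}
\item \textbf{Question:} Are the corners of \eqref{square} the Hochschild homology of the categories of quantum geometric Langlands?
\item \textbf{Question:} Does the square follow from a duality between these categories?
\end{enumerate}

\subsection{Hochschild homology at irrational level}
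Write $\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_r$ as a sum of simple ideals. Let $\Lambda_i$ be the line bundle $E\mapsto\det\RG(C,\mathfrak g_{i,E})$ on $\Bun_G$. For $\kappa\in\C^r$, let $\D_\kappa(\Bun_G)$ be the dg category of D-modules twisted by $\bigotimes\Lambda_i^{\kappa_i}$. We call $\kappa$ \emph{irrational} if no $\kappa_i$ lies in $\mathbb Q$. In that case the category does not change on restriction to a large quasi-compact open substack. We write $\Dc_\kappa(\Bun_G)$ for its subcategory of bounded complexes with coherent cohomology.

\begin{thm}[= Theorem \ref{main}]\label{intro_main}
Let $\kappa$ be irrational. For every $n\in\mathbb Z$ there are isomorphisms
\begin{align*}
\HH_n\big(\Dc_\kappa(\Bun_G)\big)&\cong\rH^{-n}(\cL\Higgs^{\sst}_G,\varphi)\\
&\cong\rH^{-n}(\cL\Flat_G,\varphi)\cong\rH^{-n}(\Loc_G(\Sigma\times S^1),\varphi).
\end{align*}
In particular, these Hochschild homology groups are finite dimensional and depend only on $G$, $g$ and $n$.
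\end{thm}

No stability condition is imposed on the left. We first show that Hochschild homology is the Borel--Moore homology of $\cL\Bun_G$ with coefficients in a rank one local system $\cK$ determined by $\kappa$. By dimensional reduction, this is the cohomology of a $\cK$-twisted DT sheaf on the loop stack of \emph{all} Higgs bundles. On the centre of an unstable Harder--Narasimhan stratum, automorphisms can be translated by a central cocharacter. Since $\kappa$ is irrational, $\cK$ has nontrivial monodromy along these translations, and the stratum contributes nothing.

\subsection{Loop nonabelian Hodge theory}
The last two isomorphisms of Theorem \ref{intro_main} give the rows of \eqref{square}. We compare Higgs bundles and flat connections through the family of $t$-connections. The Hamiltonian flow of a local trivialization of the determinant line bundle trivializes this family, together with the DT sheaves of the loop stacks. Thus we never need to compute a BPS sheaf.

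\subsection{Langlands duality}
We also show that any equivalence between categories of twisted D-modules as above preserves coherent objects.

\begin{cor}[= Corollary \ref{duality}]
An equivalence of dg categories $\D_\kappa(\Bun_G)\simeq\D_{\kappa'}(\Bun_{G^\vee})$ with $\kappa,\kappa'$ irrational induces isomorphisms between all four corners of \eqref{square}.
\end{cor}

For every almost simple $G$ and every curve, such an equivalence is the main theorem of the preprint \cite{QGL}. That preprint is used only for the columns of \eqref{square}. Theorem \ref{intro_main} does not depend on it.

\subsection{Future work}
Our isomorphisms are isomorphisms of graded complex vector spaces. We do not compare Hodge structures or BPS subspaces. At a rational level the vanishing argument fails for some unstable strata, and it would be interesting to match their contributions under Langlands duality.

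\subsection{Relation to other work}
Nonabelian Hodge theory for $\mathrm{GL}_n$ is proved for Borel--Moore homology of stacks in \cite{DHS,Hen}, and for loop stacks in \cite{Kau25}. Kinjo \cite{Kin25} expresses the BPS sheaves of general loop stacks in terms of torsion loops. The right column of \eqref{square} for $g=1$ and $G=\mathrm{SL}_p$ with $p$ prime is due to Kaubrys \cite{Kau24}. The original topological mirror symmetry conjecture of Hausel and Thaddeus is proved in \cite{GWZ,MS}.

The description of traces of categories of D-modules by loop spaces goes back to Ben-Zvi and Nadler \cite{BN}. Section \ref{sec_hh} proves the twisted coherent version that we need. McGerty and Nevins \cite{MN} relate twisted equivariant D-modules to the instability strata of the cotangent bundle, and discuss Hochschild homology in this setting. Using a generic character to isolate stable objects is familiar from point counts \cite{CBVdB,Sch}. Our use of the Hodge moduli space follows Simpson \cite{Sim97}. The cospan argument of Section \ref{sec_betti} adapts the one used for the exponential map in \cite{Kau25}.

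\section{Shifted symplectic structures and DT sheaves}
We work over $\C$. Sheaves have complex coefficients and functors are derived. If $X$ is $0$-shifted symplectic, then $\cL X$ is $(-1)$-shifted symplectic by transgression \cite{PTVV}. The fibre sequence $\ev^*\bL_X\to\bL_{\cL X}\to\ev^*\bL_X[1]$ trivializes $\det\bL_{\cL X}$. This is the \emph{loop orientation} used in \cite{Kau25,Kin25}, and $\varphi$ denotes the corresponding DT sheaf. Rescaling a symplectic form by a constant does not change $\varphi$ up to isomorphism, by transport along a path in $\C^\times$. We therefore normalize forms as convenient.

A line bundle $\Lambda$ on a stack $Y$ defines a function $\chi_\Lambda\colon\cL Y\to\Gm$. Its value at $(y,h)$ is the scalar by which $h\in\mathrm{Aut}(y)$ acts on $\Lambda_y$.

\subsection{Twisted cotangent stacks}
Write $\Fil^p(X)$ for the Hodge filtration on the completed derived de Rham complex of $X$. Let $\alpha$ be a closed $1$-form of degree $n+1$ on $W$, with underlying form $\bar\alpha$. The twisted cotangent stack $\pi\colon\To^*_\alpha[n]W\to W$ parametrizes nullhomotopies of $\bar\alpha$; see \cite{Saf}. The tautological nullhomotopy lies in $\pi^*\bL_W$. Its image in the cotangent complex of $\To^*_\alpha[n]W$ determines a lift of $\pi^*\alpha$ from $\Fil^1$ to $\Fil^2$. This lift is the symplectic form.

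For $n=-1$, the line bundle $\pi^*\det\bL_W$ defines the \emph{cotangent orientation}. We write $\varphi^{\mathrm{cot}}$ for its DT sheaf.

\begin{lem}\label{loop_cot}
Let $Y$ be a smooth Artin stack with a line bundle $\Lambda$, and let $\tau\in\C$. There is a symplectic isomorphism
\[
\cL\,\To^*_{\tau c_1(\Lambda)}Y\cong\To^*_{\tau\,d\log\chi_\Lambda}[-1]\cL Y .
\]
The loop and cotangent orientations have trivial underlying line bundles, and they differ by the unit $\pm\chi_{K_Y}^{\pm1}$.
\end{lem}
\begin{proof}
Put $\alpha=\tau c_1(\Lambda)$. Transgression is a filtered map $\Fil^\bullet(X)\to\Fil^\bullet(\cL X)[-1]$, natural in $X$. It sends $c_1(\Lambda)$ to $d\log\chi_\Lambda$, as one checks for $\B\Gm$. On $\gr^1$ it is pullback to the loop $\gamma$ followed by Poincar\'e duality $\RG(S^1,\gamma^*\bL_X)[1]\cong\bL_{\cL X,\gamma}$.

A lift of a loop $\gamma$ in $Y$ to $\To^*_\alpha Y$ is a nullhomotopy of $\gamma^*\bar\alpha$. By Poincar\'e duality this is the same as a nullhomotopy of the transgression of $\bar\alpha$. This gives the isomorphism of stacks. By construction, one tautological nullhomotopy is the transgression of the other. So the same holds for the lifts to $\Fil^2$.

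The line bundle $\det\bL_{\cL Y}$ has its own loop trivialization. We compare the orientations at a point over $(y,h)$. Let $A$ be the action of $h$ on $\mathbb T_{Y,y}$. The tangent complex is an extension of $\mathrm{fib}(A-1)$ by $\mathrm{fib}((A^\vee)^{-1}-1)$, and the loop trivialization is the product of the trivializations of these two fibres. The cotangent orientation instead identifies the second fibre with $\mathrm{fib}(A^\vee-1)$, using $(A^\vee)^{-1}-1=-(A^\vee)^{-1}(A^\vee-1)$. This changes the trivialization by $\pm(\det A)^{\pm1}$.
\end{proof}

Now let $\Lambda=\bigotimes\Lambda_i=K_{\Bun_G}$. Let $\omega$ be the $2$-shifted symplectic form on $\B G$ given by a multiple of the Killing form. We choose the multiple so that $\alpha=\int_C\ev^*\omega$ equals $c_1(\Lambda)$ \cite[Example 1.26]{Saf}. Under Serre duality, $\bar\alpha$ is the Atiyah class of the universal bundle in the direction of $C$. A $\tau$-connection is a nullhomotopy of $\tau$ times this class. So the stack of $\tau$-connections is $\To^*_{\tau\alpha}\Bun_G$ \cite[Proposition 1.24]{Saf}. For $\tau=0$ this is $\Higgs_G$ with its usual symplectic form.

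\begin{lem}\label{flat_cot}
The isomorphism $\Flat_G=\mathrm{Map}(C_{\dR},\B G)\cong\To^*_\alpha\Bun_G$ is symplectic.
\end{lem}
\begin{proof}
Let $S$ be a derived affine scheme over $\Flat_G$. The K\"unneth formula gives
\begin{align*}
\Fil^2(C_{\dR}\times S)&=\RG\big(C,\ \mathcal O_C\otimes\Fil^2(S)\to\Omega^1_C\otimes\Fil^2(S)\big),\\
\Fil^2(C\times S)&=\RG\big(C,\ \mathcal O_C\otimes\Fil^2(S)\to\Omega^1_C\otimes\Fil^1(S)\big).
\end{align*}
Hence integration over $C$ is a map of fibre sequences, natural in $S$:
\[
\begin{tikzcd}[column sep=small]
\Fil^2(C_{\dR}\times S)\arrow[r]\arrow[d]&\Fil^2(C\times S)\arrow[r]\arrow[d]&\RG(C,\Omega^1_C)[-1]\otimes\gr^1(S)\arrow[d]\\
\Fil^2(S)[-2]\arrow[r]&\Fil^1(S)[-2]\arrow[r]&\gr^1(S)[-2].
\end{tikzcd}
\]
The pullback of $\omega$ lies in the top middle term and integrates to $\alpha|_S$. Its image in the top right term is its $\Omega^1_C\otimes\bL_S$ component. This is the pairing of the Atiyah classes along $C$ and along $S$. The lift of $\omega$ to $C_{\dR}\times S$ corresponds to the nullhomotopy of the first Atiyah class given by the connection. So the transgressed form is the lift of $\alpha|_S$ given by the tautological nullhomotopy of $\bar\alpha$.
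\end{proof}

\subsection{Critical charts}\label{charts}
Let $W$ be quasi-smooth with a closed $1$-form $\beta$ of degree $0$, and let $\widetilde W\to W$ be a smooth atlas. On classical truncations, $\To^*_\beta[-1]\widetilde W$ is the base change of $\To^*_\beta[-1]W$. The tautological nullhomotopies correspond, so the d-critical structures correspond, and so do the cotangent orientations.

Locally, $\widetilde W$ is the derived zero locus of a map $s\colon V\to\C^k$ with $V$ smooth. If $\beta$ is the restriction of $df$ for a holomorphic function $f$ on $V$, then $\To^*_\beta[-1]\widetilde W$ is the derived critical locus of
\[
V\times(\C^k)^\vee\to\C,\qquad(v,\xi)\mapsto\langle\xi,s(v)\rangle+f(v).
\]
Here $\det\bL_{\widetilde W}$ is the canonical bundle of the chart, so $\varphi^{\mathrm{cot}}$ is the sheaf of vanishing cycles of this function. If $s'=As$ for an invertible matrix of functions $A$, then the substitution $\xi=A^\vee\xi'$ is an isomorphism of oriented charts. It induces the gluing isomorphism of $\varphi^{\mathrm{cot}}$ \cite[Theorem 6.9]{BBDJS}.

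\subsection{Dimensional reduction and hyperbolic localization}
We use the following two theorems.

\begin{thm}[\cite{Kin22}]\label{dimred}
For a quasi-smooth derived Artin stack $W$, we have $\pi_*\varphi^{\mathrm{cot}}_{\To^*[-1]W}\cong\omega_W[-\mathrm{vdim}\,W]$, where $\omega_W$ is the dualizing complex.
\end{thm}

\begin{thm}[{\cite[Theorem B]{KPS}}, see also \cite{Des}]\label{hyploc}
Let $X$ be a quasi-separated oriented $(-1)$-shifted symplectic stack with affine stabilizers. Consider the maps $\mathrm{Grad}\,X\xleftarrow{\gr}\mathrm{Filt}\,X\xrightarrow{\ev}X$. Up to a locally constant shift, $\gr_*\ev^!\varphi_X$ is the DT sheaf of $\mathrm{Grad}\,X$, for the pulled back symplectic form and an induced orientation.
\end{thm}

\section{Hochschild homology of twisted D-modules}\label{sec_hh}
\subsection{Twisted D-modules}
\begin{notation}\label{quot}
Let $Y=Z/H$, with $Z$ smooth and quasi-projective and $H$ connected reductive, and let $q\colon Z\to Y$ be the quotient map. Let $\Lambda_1,\dots,\Lambda_r$ be line bundles on $Y$. After replacing $Z$ by a $\Gm^r$-torsor, they come from characters $\chi_i$ of $H$. We also write $\chi_i$ for $\chi_{\Lambda_i}$. For $\kappa\in\C^r$, let $\cK$ be the rank one local system on $\cL Y$ spanned by the branches of $\prod\chi_i^{\kappa_i}$.
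\end{notation}

The heart of $\D_\kappa(Y)$ consists of weakly $H$-equivariant D-modules on $Z$ on which the two actions of $\mathrm{Lie}\,H$ differ by $\sum\kappa_i\,d\chi_i$. We use the formalism of \cite[Sections 6--8]{DG}, which applies unchanged with a twist. The category $\D_\kappa(Y)$ is compactly generated by the D-modules induced from perfect complexes. Verdier duality is an anti-equivalence $\mathbb D\colon\Dc_\kappa(Y)\to\Dc_{-\kappa}(Y)$, and for coherent objects
\begin{equation}\label{hom}
\Hom(\cF,\cF')\cong\RG_{\dR}(Y,\mathbb D\cF\otimes^!\cF').
\end{equation}
Here $\RG_{\dR}$ is ordinary, not renormalized, de Rham cohomology.

Morphisms out of a coherent object can be computed by descent along $q$. For a bounded below target, this gives a uniformly bounded below cosimplicial complex. Two facts therefore carry over from schemes. First, $\Hom$ between coherent objects satisfies the K\"unneth formula. Second, for $\cF$ coherent, $\Hom(\cF,-)$ commutes with filtered colimits in the heart.

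\begin{lem}\label{strata}
The stack $Y$ has a finite stratification by smooth locally closed substacks with the following property. Each stratum has a finite \'etale cover by a classifying stack $\B_V\Gamma$, where $V$ is smooth affine and $\Gamma\to V$ is a smooth affine group scheme with connected fibres, and one of the following holds.
\begin{enumerate}
\item $\sum\kappa_i\,d\chi_i$ is the differential of a character of $\Gamma$, and the twist is trivial on $\B_V\Gamma$.
\item $\sum\kappa_i\,d\chi_i$ is not integral on some cocharacter of $\Gamma$, and $\D_\kappa(\B_V\Gamma)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
A reduced stack of finite type is generically a gerbe over a smooth variety. After shrinking, the gerbe has a section over a finite \'etale cover $V$. Passing to the identity component of the stabilizer is a further finite \'etale cover. We may assume that the $\Lambda_i$ are trivial on $V$.

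The characters of a connected affine group form a saturated sublattice of the characters of a maximal torus. So, at the geometric generic point, $\sum\kappa_i\,d\chi_i$ either integrates to a character or is non-integral on a cocharacter. This spreads out after replacing $V$ by an open subset of a finite cover. In the first case the character gives a line bundle that removes the twist. In the second case an object of the heart carries a $\Gm$-action whose differential is a non-integral scalar, so it vanishes. We conclude by Noetherian induction.
\end{proof}

\subsection{The diagonal}
The twist $(-\kappa,\kappa)$ on $Y\times Y$ is trivial along the diagonal $\Delta$. So $\Delta_*\omega_Y$ is an object of $\D_{(-\kappa,\kappa)}(Y\times Y)$. It is bounded and holonomic, hence coherent.

\begin{lem}\label{diagonal}
The object $\Delta_*\omega_Y$ lies in the thick subcategory generated by external products of coherent objects.
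\end{lem}
\begin{proof}
We first show that it lies in the thick subcategory $\mathcal T$ generated by external products of \emph{bounded} objects. Direct images along locally closed immersions and finite \'etale maps preserve boundedness and commute with external products. The object $\omega_Y$ is a finite extension of the direct images of the dualizing complexes of the strata. The dualizing complex of a stratum is a summand of the direct image of that of a finite \'etale cover. So we may assume that $Y=\B_V\Gamma$ as in Lemma \ref{strata}.

In case (2) the category of $Y\times Y$ is zero. In case (1), since $\Gamma$ has connected fibres, each cohomology object of $\Delta_*\omega_Y$ is pulled back from a coherent D-module on $V\times V$. Such a module is perfect over $\mathcal D_V\boxtimes\mathcal D_V$. Hence $\Delta_*\omega_Y\in\mathcal T$.

Now apply the restricted Yoneda functor to $\mathrm{Ind}\,\Dc_{(-\kappa,\kappa)}(Y\times Y)$. It commutes with filtered colimits in the heart. Every object in the heart of $\D_{\pm\kappa}(Y)$ is the union of its coherent subobjects. So $\mathcal T$ is mapped into the localizing subcategory generated by external products of coherent objects. These generators and $\Delta_*\omega_Y$ are compact in the ind-category. Therefore $\Delta_*\omega_Y$ lies in the thick subcategory that they generate.
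\end{proof}

\begin{thm}\label{hh}
There is an isomorphism $\HH(\Dc_\kappa(Y))\cong\RG(\cL Y,\omega_{\cL Y}\otimes\cK)$.
\end{thm}
\begin{proof}
Put $\cA=\Dc_\kappa(Y)$. By the K\"unneth formula, $(\cF,\cF')\mapsto\mathbb D\cF\boxtimes\cF'$ is a fully faithful functor $\cA^{\mathrm{op}}\otimes\cA\to\Dc_{(-\kappa,\kappa)}(Y\times Y)$. Hochschild homology is the tensor product, over $\cA^{\mathrm{op}}\otimes\cA$, of the right module $\Hom(\cF',\cF)$ and the left module $\Hom(\cF,\cF')$. By \eqref{hom} and the projection formula,
\[
\Hom(\cF',\cF)\cong\Hom(\mathbb D\cF\boxtimes\cF',\Delta_*\omega_Y),\qquad
\Hom(\cF,\cF')\cong\RG_{\dR}\big(Y,\Delta^!(\mathbb D\cF\boxtimes\cF')\big).
\]
By Lemma \ref{diagonal}, the right module is perfect and is represented by $\Delta_*\omega_Y$. So the tensor product is the value of the left module on this object, namely $\RG_{\dR}(Y,\Delta^!\Delta_*\omega_Y)$.

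We apply base change to $\cL Y=Y\times_{Y\times Y}Y$. The two projections give two trivializations of $\Lambda_i^{-1}\boxtimes\Lambda_i$ over $\cL Y$, with ratio $\chi_i$. So the two trivializations of the twist differ by the connection $\sum\kappa_i\,d\log\chi_i$. We obtain the de Rham cohomology of $\omega_{\cL Y}$ tensored with this connection or its dual. The connection is regular, so this is $\RG(\cL Y,\omega_{\cL Y}\otimes\cK^{\pm1})$. Reversing loops exchanges the two signs.
\end{proof}

\subsection{Coherence is intrinsic}
Call $\cF\in\D_\kappa(Y)$ \emph{weakly bounded} if $\Hom(\mathcal P,\cF)$ has bounded cohomology for every compact $\mathcal P$. Let $\cA_0$ be the class of compact objects. Let $\cA_{k+1}$ be the class of weakly bounded $\cF$ that admit a map $\cF\to\cF[d]$, with $d>0$, whose cone lies in $\cA_k$.

\begin{prop}\label{intrinsic}
We have $\Dc_\kappa(Y)=\bigcup_k\cA_k$. Hence any equivalence $\D_\kappa(Y)\simeq\D_{\kappa'}(Y')$ preserves coherent objects.
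\end{prop}
\begin{proof}
Bounded objects are weakly bounded, because $Y$ has finite quasi-coherent cohomological dimension. The ring $\rH^*(\B H)$ is a polynomial ring on generators of positive degree. The iterated cone $\mathrm{Kos}$ of these generators on $\omega_Y$ is dualizable. Up to shifts, it is self-dual and isomorphic to $q_*\omega_Z$. So for coherent $\cF$ we have, up to shifts,
\[
\Hom(\cF\otimes^!\mathrm{Kos},-)\cong\Hom(\cF,q_*q^!(-))\cong\Hom(q^!\cF,q^!(-)).
\]
Thus $\cF\otimes^!\mathrm{Kos}$ is compact. The intermediate cones are coherent, so $\cF$ lies in some $\cA_k$.

Conversely, compact objects are coherent, because $q^!$ has a continuous right adjoint. It remains to treat a weakly bounded $\cF$ with a map $z\colon\cF\to\cF[d]$ whose cone is coherent. The objects $\mathrm{colim}_n\cF[nd]$ and $\lim_n\cF[-nd]$ receive no nonzero maps from compact objects, so they vanish. The map $z$ is an isomorphism on cohomology in large degrees, so the first vanishing shows that $\cF$ is bounded above. The second gives $\cF\cong\lim_n\mathrm{cone}(\cF[-nd]\to\cF)$. These cones are uniformly bounded below, so $\cF$ is bounded below. Finally, each map $\mathcal H^i(\cF)\to\mathcal H^{i+d}(\cF)$ has coherent kernel. Descending induction on $i$ shows that $\cF$ is coherent.
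\end{proof}

\begin{remark}
Compact objects can form a smaller category than coherent ones. For $Y=\B H$ and $\kappa=0$, Theorem \ref{hh} gives the cohomology of the adjoint quotient $H/H$, while the compact objects give its homology. This is why DT cohomology corresponds to coherent objects.
\end{remark}

\section{Localization to semistable Higgs bundles}
From now on $\kappa$ is irrational and the $\Lambda_i$ are the determinant line bundles on $\Bun_G$. We put $\chi=\prod\chi_i=\chi_\Lambda$. Every quasi-compact open substack of $\Bun_G$ has a presentation as in Notation \ref{quot}.

\subsection{Main theorem of this section}
\begin{thm}\label{dolbeault}
There is an isomorphism $\HH(\Dc_\kappa(\Bun_G))\cong\RG(\cL\Higgs^{\sst}_G,\varphi)$.
\end{thm}
\begin{proof}
We have
\begin{align*}
\HH(\Dc_\kappa(\Bun_G))&\cong\RG(\cL\Bun_G,\omega\otimes\cK)&&\text{Theorem \ref{hh}, Proposition \ref{support}}\\
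&\cong\RG(\cL\Higgs_G,\varphi^{\mathrm{cot}}\otimes\cK)&&\text{Lemma \ref{loop_cot}, Theorem \ref{dimred}}\\
&\cong\RG(\cL\Higgs^{\sst}_G,\varphi^{\mathrm{cot}}\otimes\cK)&&\text{Proposition \ref{unstable}}\\
&\cong\RG(\cL\Higgs^{\sst}_G,\varphi)&&\text{Lemma \ref{torsion}}.
\end{align*}
The second line uses that $\cL\Bun_G$ is quasi-smooth of virtual dimension zero. Propositions \ref{support} and \ref{unstable} and Lemma \ref{torsion} are proved below.
\end{proof}

\subsection{Translations}
\begin{lem}\label{translation}
Let $X$ be a stack of finite type, and let $a\colon\Gm\times X\to X$ be a map such that $(\mathrm{pr}_1,a)$ is an automorphism of $\Gm\times X$. Let $\cG$ be a constructible complex with $a^*\cG\cong\cK'\boxtimes\cG$, for a nontrivial rank one local system $\cK'$ on $\Gm$. Then $\RG(X,\cG)=0$.
\end{lem}
\begin{proof}
We have $\rH^*(\Gm)\otimes\rH^*(X,\cG)\cong\rH^*(\Gm\times X,a^*\cG)\cong\rH^*(\Gm,\cK')\otimes\rH^*(X,\cG)=0$.
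\end{proof}

Let $b_i$ be the Killing form of $\mathfrak g_i$, extended by zero to $\mathfrak g$. Let $L$ be a Levi subgroup and $E$ an $L$-bundle whose degree is the rational cocharacter $\nu$ of the centre of $L$. By Riemann--Roch, a central cocharacter $\lambda$ of $L$ acts on the fibre of $\Lambda_i$ at $E$ with weight
\begin{equation}\label{weight}
\sum_{\beta\text{ root of }\mathfrak g_i}\beta(\lambda)\big(\beta(\nu)+1-g\big)=b_i(\lambda,\nu).
\end{equation}

\subsection{Very unstable bundles}
\begin{prop}\label{support}
There is a quasi-compact open $Y\subset\Bun_G$ such that, for every open $Y'\supset Y$, restriction gives $\D_\kappa(Y')\simeq\D_\kappa(Y)$ and $\RG(\cL Y',\omega\otimes\cK)\cong\RG(\cL Y,\omega\otimes\cK)$.
\end{prop}
\begin{proof}
Choose $Y$ to contain all bundles whose Harder--Narasimhan type $\nu$ satisfies $\beta(\nu)\le\max(2g-2,0)$ for every simple root $\beta$. Let $E\notin Y$, and choose a simple root $\beta$, say of $\mathfrak g_i$, for which this inequality fails. Let $P$ be the corresponding maximal parabolic, with Levi $L$. The canonical reduction of $E$ gives a $P$-bundle. The vector bundles associated with the graded pieces of the nilradical of $P$ have all Harder--Narasimhan slopes at least $\beta(\nu)>2g-2$. So their $\rH^1$ vanishes, and the $P$-bundle reduces to $L$.

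A positive multiple $\lambda$ of the fundamental coweight dual to $\beta$ is therefore a cocharacter of $\mathrm{Aut}(E)$. By \eqref{weight}, its weight on $\Lambda_j$ is zero for $j\ne i$ and is a positive integer $w$ for $j=i$. In particular $\kappa_iw\notin\mathbb Z$.

By passing to a limit, we may assume that $Y'$ is quasi-compact. Apply Lemma \ref{strata} to the pieces of a smooth stratification of $Y'\setminus Y$. Case (1) cannot occur, which gives the first claim. The direct image of $\omega\otimes\cK$ along $\cL Y'\to Y'$ has $!$-fibre $\RG(\mathrm{Aut}(E),\omega\otimes\cK)$ at $E$. For $E\notin Y$ this vanishes by Lemma \ref{translation}, applied to multiplication by $\lambda$. This gives the second claim.
\end{proof}

By Proposition \ref{intrinsic}, the category $\Dc_\kappa(\Bun_G)=\Dc_\kappa(Y)$ does not depend on the choice of $Y$.

\subsection{Unstable Higgs bundles}
\begin{prop}\label{unstable}
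Restriction to $\cL\Higgs^{\sst}_G$ induces an isomorphism on the cohomology of $\varphi^{\mathrm{cot}}\otimes\cK$.
\end{prop}
\begin{proof}
The Harder--Narasimhan stratification of $\Higgs_G$ is a $\Theta$-stratification \cite{FHZ}. Consider an unstable stratum, of type $\nu\neq0$. Let $P$ and $L$ be the parabolic and Levi subgroups defined by $\nu$. The stratum is the preimage in $\Higgs_P$ of the stack $\Higgs_L^{\nu,\sst}$ of semistable $L$-Higgs bundles of degree $\nu$. Taking loops commutes with $\mathrm{Filt}$ and $\mathrm{Grad}$. On classical truncations, the loop stack of a locally closed substack is its preimage in the loop stack. So $\cL\Higgs_G$ is stratified by locally closed substacks
\[
\ev\colon S_\nu=\gr^{-1}(X_\nu)\to\cL\Higgs_G,\qquad X_\nu=\cL\Higgs_L^{\nu,\sst}.
\]
It is exhausted by open finite unions of strata. It therefore suffices to prove that $\RG(S_\nu,\ev^!(\varphi^{\mathrm{cot}}\otimes\cK))=0$ for $\nu\ne0$.

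Determinants are multiplicative in filtrations, so $\ev^*\cK\cong\gr^*\cK$. The stack $X_\nu$ is open in $\To^*[-1]\cL\Bun_L$. The pulled back symplectic form is the cotangent form, since the Liouville form restricts to the Liouville form. By Theorem \ref{hyploc}, the complex in question is, up to shifts on the components,
\[
\RG(X_\nu,\varphi^{\mathrm{cot}}\otimes\eta\otimes\cK),
\]
where $\eta$ is a local system with monodromy $\pm1$ that compares two orientations.

Choose $i$ such that the component $\nu_i$ of $\nu$ in $\mathfrak g_i$ is nonzero. Let $\lambda$ be twice a positive integral multiple of $\nu_i$. It is a central cocharacter of $L$. Multiplying loops by $\lambda(u)$ defines an automorphism of $\Gm\times\cL\Bun_L$ over $\Gm$. Its cotangent lift preserves the symplectic form, the cotangent orientation and the semistable locus. We obtain a map $a\colon\Gm\times X_\nu\to X_\nu$ as in Lemma \ref{translation}, with $a^*\varphi^{\mathrm{cot}}\cong\C\boxtimes\varphi^{\mathrm{cot}}$. Since $\lambda$ is divisible by two, we also have $a^*\eta\cong\C\boxtimes\eta$.

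By \eqref{weight}, $a^*\cK\cong\cK'\boxtimes\cK$, where $\cK'$ is spanned by the branches of $u^{\kappa_ib_i(\lambda,\nu)}$. The number $b_i(\lambda,\nu)$ is a positive integer and $\kappa_i\notin\mathbb Q$. So $\cK'$ is nontrivial, and Lemma \ref{translation} applies.
\end{proof}

\subsection{The semistable locus}
Let $t\colon\Hod^{\sst}_G\to\mathbb A^1$ be the classical stack of semistable $t$-connections. It is of finite type \cite{Sim97,FHZ}. Its fibres over $0$ and $1$ are the truncations of $\Higgs^{\sst}_G$ and $\Flat_G$. Let $\cX$ be its inertia stack, and let $\cX_\tau$ be the fibre of $\cX$ over $\tau$.

\begin{lem}\label{torsion}
The functions $\chi_i$ are locally constant on the points of $\cX$, with values in roots of unity. Hence $\cK$ is trivial on $\cX$, and $\varphi\cong\varphi^{\mathrm{cot}}$ on $\cX_0$ and on $\cX_1$.
\end{lem}
\begin{proof}
Let $\lambda$ be a cocharacter of the automorphism group of a semistable $t$-connection on $E$. The induced $t$-connection on $\mathfrak g_{i,E}$ is semistable of degree zero. So each of its $\lambda$-weight summands $V_k$ has degree zero. The weight of $\lambda$ on $\Lambda_i$ is thus $(1-g)\sum_kk\,\mathrm{rk}\,V_k$, which vanishes because $\mathfrak g_{i,E}$ is self-dual. It follows that $\chi_i$ is trivial on the identity component of every stabilizer. This proves the first claim. The claim about orientations follows from Lemmas \ref{loop_cot} and \ref{flat_cot}, since a locally constant unit has a square root.
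\end{proof}

\section{Deformation to flat connections}
In this section we prove the following theorem.

\begin{thm}\label{derham}
There is an isomorphism $\RG(\cL\Higgs^{\sst}_G,\varphi)\cong\RG(\cL\Flat_G,\varphi)$.
\end{thm}

\begin{remark}
The proof has three steps.
\begin{enumerate}
\item We construct a perverse sheaf $\Phi$ on $\cX$ that restricts to the DT sheaves of the fibres.
\item We show that its direct image to the Hodge moduli space is locally constant in $t$.
\item We use the scaling action to rule out a change of cohomology at infinity.
\end{enumerate}
\end{remark}

\subsection{The Hodge moduli space}
We use the following facts from \cite[Sections 10--11]{Sim97} and \cite{FHZ}. The stack $\Hod^{\sst}_G$ has a quasi-projective good moduli space $M$. The scaling action of $\Gm$ on $M$ has all limits at zero and proper fixed locus. The set $M^c$ of points that have a limit at infinity is the zero fibre of the Hitchin map. It is a compact subset of $M_0=t^{-1}(0)$. The actions of $\Gm$ on $M\setminus M^c$ and on $M^+=(M\times\mathbb A^1)\setminus(M^c\times0)$ are proper with compact quotient \cite[Theorem 11.2]{Sim97}.

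\begin{lem}\label{contraction}
Let $Q$ be a bounded below complex on $M$ whose cohomology sheaves are constant on $\mathbb R_{>0}$-orbits. Then $\RG(M,Q)\cong\RG(M^c,Q|_{M^c})$.
\end{lem}
\begin{proof}
The space $M\setminus M^c$ is a principal $\mathbb R_{>0}$-bundle over a compact Hausdorff space. So it equals $\mathbb R_{>0}\times S$ for a compact subset $S$. Define $\rho\colon M\to[0,\infty)$ by $\rho(rs)=r$ for $s\in S$ and $\rho|_{M^c}=0$. We claim that $\rho$ is continuous and proper.

Suppose that $r_ns_n\to x\in M^c$ with $r_n$ bounded away from zero. Then $r_n\to\infty$. After passing to a subsequence, both $(s_n,r_n^{-1})$ and $r_n\cdot(s_n,r_n^{-1})=(r_ns_n,1)$ converge in $M^+$. This contradicts properness of the action. Hence $\rho$ is continuous.

Now suppose that $r_n\to0$. After passing to a subsequence, there are $u_n>0$ such that $(u_nr_ns_n,u_n)$ converges to some $(x,u)\in M^+$. Then $\rho(x)=0$, so $u\ne0$, and $r_ns_n$ converges. Since $M^c$ is compact, it follows that $\rho$ is proper.

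The complex $\rho_*Q$ is locally constant on $(0,\infty)$. So its global sections are its stalk at $0$, and proper base change finishes the proof.
\end{proof}

\subsection{A family of DT sheaves}
Choose a quasi-compact open $Y=Z/H$ in $\Bun_G$ that contains the image of $\Hod^{\sst}_G$. Let $\mu$ be the moment map of $\To^*Z$. Then $\Hod^{\sst}_G=R/H$ and $\cX=I/H$, where
\[
R\subset\{(p,t)\in\To^*Z\times\mathbb A^1\mid\mu(p)=t\,d\chi\}\ \text{ is open},\qquad I=\{(p,t,h)\in R\times H\mid hp=p\}.
\]
Fix a point $(p_0,t_0,h_0)\in I$ and put $c=\chi(h_0)$. Choose local coordinates $x$ on $Z$ at the image of $p_0$, with dual coordinates $\xi$. Let $f=\log(\chi/c)$ be the branch that vanishes at $h_0$, and put
\begin{equation}\label{chart}
F(x,\xi,h,t)=\langle\xi,h(x)-x\rangle-tf(h).
\end{equation}
The stack $\cL Y$ has an atlas that is locally the derived zero locus of $h(x)-x$ in $Z\times H$. By Lemma \ref{loop_cot} and Subsection \ref{charts}, the functions $F|_{t=\tau}$ are critical charts for the atlas $I_\tau$ of $\cX_\tau$, and their vanishing cycles compute $\varphi^{\mathrm{cot}}$.

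Let $W_c$ be the derived fibre of $\chi\colon\cL Y\to\Gm$ over $c$. It is quasi-smooth, and its atlas is cut out by the additional equation $f=0$. So $F$ itself is a critical chart for the atlas of $\To^*[-1]W_c$, with $-t$ as the coordinate dual to $f$. By Lemma \ref{torsion}, this identifies $\cX_{\mathrm{red}}$ with an open substack of the reduced truncation of $\coprod_c\To^*[-1]W_c$.

Let $\Phi$ be the restriction to $\cX$ of the DT sheaf $\varphi^{\mathrm{cot}}$ of this disjoint union. On the chart \eqref{chart} it is the sheaf of vanishing cycles of $F$. Since $F$ is linear in $(\xi,t)$, the sheaf $\Phi$ is locally constant along the orbits of the scaling action.

\subsection{A Hamiltonian flow}
By Lemma \ref{torsion} and \cite[Theorem 10.3]{Alp}, some positive power $\Lambda^m$ descends to $M$. Let $M'\subset M$ be an affine open on which the descended line bundle is trivial. Its preimage $R'\subset R$ is affine, and it carries a unit $\theta$ with $\theta(hp,t)=\chi(h)^m\theta(p,t)$.

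Let $\mathcal I$ be the ideal of $R$ in $\To^*Z\times\mathbb A^1$. Since $H$ is reductive, $\theta$ lifts to a semi-invariant $\tilde\theta$ of the same weight on the first order neighbourhood of $R'$. Locally, choose a holomorphic function $\vartheta$ with $e^{m\vartheta}\equiv\tilde\theta$ modulo $\mathcal I^2$. Then $d\vartheta|_{R'}$ is globally defined and $H$-invariant. So the same holds for the vector field
\begin{equation}\label{field}
v=\partial_t+\vartheta_x\,\partial_\xi-\vartheta_\xi\,\partial_x
\end{equation}
along $R'$. Here subscripts denote partial derivatives, and we sum over the coordinates. For $a\in\mathrm{Lie}\,H$ we have $v(\langle\mu,a\rangle)=a(\vartheta)=d\chi(a)$ on $R'$. Hence $v$ kills $\mu-t\,d\chi$. So $v$ is an $H$-invariant vector field on $R'$ with $v(t)=1$. Its flow acts on the preimage of $R'$ in $I$, leaving $h$ unchanged.

\begin{prop}\label{flow}
The pullback of $\Phi$ to $I$ is constant along the flow lines of $v$. Moreover, for $i_\tau\colon\cX_\tau\to\cX$ we have $i_\tau^!\Phi[1]\cong\varphi^{\mathrm{cot}}$.
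\end{prop}
\begin{proof}
We work in the chart \eqref{chart}. Let $J$ be the ideal generated by the derivatives of $F$ in $x$, $\xi$ and $h$. Put $p=(x,\xi+F_x)$. Since $\xi+F_x=\xi\circ dh$ and $F_\xi=h(x)-x$, we have
\[
hp=(x+F_\xi,\xi).
\]
The derivatives of $F$ along the right invariant vector fields of $H$ are the components of $\mu(hp)-t\,d\chi$. So the pullback of $\mathcal I$ along $(p,t)$ lies in $J$. Semi-invariance of $\tilde\theta$ now gives
\[
\vartheta(x+F_\xi,\xi,t)-\vartheta(x,\xi+F_x,t)\equiv f(h)\pmod{J^2}.
\]
The branches agree because both sides vanish at $(p_0,t_0,h_0)$. By Taylor expansion,
\[
\vartheta_xF_\xi-\vartheta_\xi F_x\equiv f=-F_t\pmod{J^2}.
\]
Read \eqref{field} as a vector field on the whole chart. The last congruence says that $v(F)\in J^2$. Write $v(F)=\sum_j\beta_j\,\partial_jF$ with $\beta_j\in J$, where $\partial_j$ runs over the derivatives in $x$, $\xi$ and $h$. Then $\tilde v=v-\sum_j\beta_j\partial_j$ satisfies
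\[
\tilde v(F)=0,\qquad\tilde v(t)=1,\qquad\tilde v|_I=v.
\]
The flow of $\tilde v$ locally identifies the chart with the product of its slice $t=t_0$ and a disc. It identifies $F$ with the pullback of $F|_{t=t_0}$. This proves the first claim.

It also shows that $i_\tau^!\Phi[1]\cong i_\tau^*\Phi[-1]$, and that the natural restriction map from the latter to the vanishing cycles of $F|_{t=\tau}$ is an isomorphism. A change of the coordinates $x$ multiplies $h(x)-x$ by an invertible matrix independent of $t$. So it induces an isomorphism of charts over $\mathbb A^1$, as in Subsection \ref{charts}. The restriction maps commute with these isomorphisms, and they glue to an isomorphism of perverse sheaves on $I_\tau$. This descends to $\cX_\tau$ because $H$ is connected.
\end{proof}

\subsection{Proof of Theorem \ref{derham}}
Let $P$ be the direct image of $\Phi$ along $\cX\to M$. Fix $y\in M_0$ and choose $M'\ni y$ as above. The vector field $v$ descends to $M'$.

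The points of $R'$ whose flow line exists for all complex times of modulus at most $\epsilon$ form an open $H$-stable set. For small $\epsilon$, this set contains the closed orbit over $y$. The map $R'\to M'$ sends $H$-stable closed sets to closed sets in the classical topology \cite{Nee}. So this open set contains the whole preimage of a neighbourhood of $y$.

It follows that $y$ has a neighbourhood $O\times D$, with $O\subset M_0$ open and $D$ a disc in the coordinate $t$, over which the flow identifies $\cX$ with $\cX|_O\times D$. By Proposition \ref{flow}, $\Phi$ is constant along $D$. So $P$ is pulled back from $O$ on this neighbourhood. Consequently the complex
\[
Q=\underline{\RG}_{\{\mathrm{Re}\,t\ge0\}}(P)
\]
has zero stalks on $M_0$. It is also constant on $\mathbb R_{>0}$-orbits. Lemma \ref{contraction} gives $\RG(M,Q)=0$.

The complex $t_*\Phi$ on $\mathbb A^1$ is locally constant away from $0$, by the scaling action. Its vanishing cycles at $0$ are therefore $\RG_{\{\mathrm{Re}\,t\ge0\}}(\mathbb A^1,t_*\Phi)=\RG(M,Q)=0$. So $t_*\Phi$ is constant, and its $!$-fibres at $0$ and $1$ are isomorphic. By base change and Proposition \ref{flow}, its $!$-fibre at $\tau$ is $\RG(\cX_\tau,\varphi^{\mathrm{cot}})[-1]$. Lemma \ref{torsion} finishes the proof. \qed

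\section{Local systems and Langlands duality}\label{sec_betti}
\subsection{The Riemann--Hilbert map}
Taking monodromy is a $G$-equivariant isomorphism of analytic spaces between framed flat $G$-bundles and $\Hom(\pi_1\Sigma,G)$ \cite{Sim94}. So it identifies the analytifications of the classical truncations of $\cL\Flat_G$ and $\Loc_G(\Sigma\times S^1)$. We normalize the symplectic forms so that the traces on $\rH^2_{\dR}(C)\cong\rH^2(\Sigma,\C)$ agree.

\begin{prop}\label{betti}
This identification preserves d-critical structures and loop orientations. Hence it identifies the DT sheaves.
\end{prop}
\begin{proof}
Consider the atlas of pairs $(\rho,h)$, where $\rho\colon\pi_1\Sigma\to G$ is a representation and $h\in G$ commutes with $\rho$. The germ of a d-critical structure lies in $\mathcal O_U/\mathfrak a^2$, where $\mathfrak a$ is the ideal of a local embedding into a smooth space $U$. By Krull's intersection theorem, it is determined by its pullbacks to Artinian subschemes. On a classical scheme, these pullbacks are the classes of the pulled back closed $2$-forms of degree $-1$. See \cite[Section 4]{Kau25} for both facts. So it suffices to compare the two closed forms at a point $(\rho,h)$ with values in an Artinian local $\C$-algebra $A$.

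Regard $G(A)$ as a complex algebraic group, and let $\Gamma$ be the Zariski closure of the image of $\rho$. Then $\rho$ defines a $\Gamma$-local system on $\Sigma$ and a flat algebraic $\Gamma$-bundle on $C$. These give a cospan
\[
\Sigma_{\B}\longrightarrow\B\Gamma\longleftarrow C_{\dR}.
\]
Since $h$ centralizes $\Gamma$, we obtain a map $\B\Gamma\times S^1\times\mathrm{Spec}\,A\to\B G$. Its pullbacks along the cospan are the two $A$-points that we are comparing.

The stack $\B\Gamma$ is $\mathcal O$-compact in the sense of \cite{PTVV}. By functoriality of integration, both closed forms are transgressions of the form of $\B G$ along $\B\Gamma\times S^1$. They are taken with respect to the two functionals
\[
\rH^2(\B\Gamma,\mathcal O)\to\rH^2(\Sigma,\C)\to\C,\qquad\rH^2(\B\Gamma,\mathcal O)\to\rH^2_{\dR}(C)\to\C.
\]
A class in $\rH^2(\B\Gamma,\mathcal O)$ is represented by a Yoneda extension of finite dimensional representations of $\Gamma$. The associated extensions of local systems and of flat bundles correspond under Riemann--Hilbert. So the functionals agree, and hence the d-critical structures agree.

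The two orientations are now trivializations of the same canonical bundle on a reduced analytic stack, so we can compare them at points. At a point, the identification of this bundle with $\det\bL$ is determined by the cohomology of the tangent complex and its pairing; see \cite[Theorem 3.18]{BBBBJ} and \cite{KPS}. The loop trivialization is determined by the long exact sequence of $h-1$ acting on $\rH^*(\Sigma,\mathrm{ad}\,\rho)$. The de Rham isomorphism identifies all of these data.
\end{proof}

\subsection{The comparison theorem}
\begin{thm}\label{main}
Let $G$ be connected semisimple, $C$ a smooth connected projective curve and $\kappa$ an irrational level. Then
\[
\HH\big(\Dc_\kappa(\Bun_G)\big)\cong\RG(\cL\Higgs^{\sst}_G,\varphi)\cong\RG(\cL\Flat_G,\varphi)\cong\RG(\Loc_G(\Sigma\times S^1),\varphi).
\]
These complexes have finite dimensional cohomology in each degree.
\end{thm}
\begin{proof}
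The isomorphisms are Theorem \ref{dolbeault}, Theorem \ref{derham} and Proposition \ref{betti}. The last complex is the cohomology of a perverse sheaf on a stack of finite type.
\end{proof}

\subsection{Langlands duality}
Let $G$ be almost simple with lacing number $\ell$, and let $c\in\C\setminus\mathbb Q$. The main theorem of \cite{QGL} is an equivalence between the full categories of twisted D-modules on $\Bun_G$ and on $\Bun_{G^\vee}$, at the shifted levels $c$ and $-1/(\ell c)$. It holds for every curve and every global form of $G$, and includes all connected components. The exponent of the determinant line bundle is a nonconstant affine function of the shifted level with rational coefficients. So both levels are irrational in our sense.

\begin{cor}\label{duality}
Let $G$ be connected semisimple. An equivalence of dg categories $\D_\kappa(\Bun_G)\simeq\D_{\kappa'}(\Bun_{G^\vee})$ with $\kappa,\kappa'$ irrational induces isomorphisms of graded vector spaces
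\begin{align*}
\rH^*(\cL\Higgs^{\sst}_G,\varphi)&\cong\rH^*(\cL\Higgs^{\sst}_{G^\vee},\varphi),\\
\rH^*(\Loc_G(\Sigma\times S^1),\varphi)&\cong\rH^*(\Loc_{G^\vee}(\Sigma\times S^1),\varphi).
\end{align*}
In particular, by \cite{QGL}, the four corners of \eqref{square} are isomorphic for every almost simple group and every genus.
\end{cor}
\begin{proof}
By Propositions \ref{support} and \ref{intrinsic}, the equivalence restricts to the coherent subcategories. It therefore induces an isomorphism on their Hochschild homology. Now apply Theorem \ref{main} to $G$ and to $G^\vee$.
\end{proof}

\end{document}
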